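\documentclass[leqno,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\Abs}[1]{\lVert #1\rVert}
\newcommand{\inner}[2]{\langle #1,#2\rangle}

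\title{Plurisubharmonic functions and the computability of the PPT entanglement cost}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent
We prove that the entanglement cost of a bipartite quantum state under PPT operations, with asymptotically vanishing error, is computable: a semidefinite program on $n$ copies determines it up to $O(n^{-c})$.
For general states, computability had been established only for the zero-error variant of this cost.
\end{abstract}

\section{Introduction}

Bennett, DiVincenzo, Smolin, and Wootters \cite{BDSW} measure the entanglement of a bipartite state by the rate at which maximally entangled states must be spent to prepare many copies of it with an error tending to zero.
Hayden, Horodecki, and Terhal \cite{HHT} express this \emph{entanglement cost} as a limit over the number of copies.
Such a formula produces upper bounds which converge, but it does not tell how far any of them is from the limit.
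Rains \cite{Rai} enlarges the class of local operations with classical communication to the class of PPT operations, which is cut out by semidefinite constraints.
Audenaert, Plenio, and Eisert \cite{APE} began the study of the corresponding cost $E_C$.
For a fixed number of copies this is a problem in semidefinite programming.
The limit, however, remains; and it has been an open problem whether $E_C$ can be computed at all.

Lami, Mele, and Regula \cite{LMR}, building on work of Wang and Wilde \cite{WW}, solve the variant of this problem in which the copies have to be prepared \emph{exactly}; see also Mele, Sen, and Lami \cite{MSL}.
The exact cost differs from $E_C$ already for pure states.
For $E_C$ itself there are computable lower bounds \cite{WD,LR,WJZ,FFF}, as well as a recent exponential strong converse \cite{AAEC}.
To our knowledge, no computable sequence of lower bounds had been shown to converge to $E_C$ for every state.

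This article has two aims:
(a) to bound the speed at which the limit defining $E_C$ is approached, uniformly in the state, and
(b) to deduce that $E_C$ is computable.
Section~\ref{Sec_Cost} recalls the definitions and ends with the precise statement, Theorem~\ref{Thm_Main}.
Section~\ref{Sec_Amplification} proves the easier of the two inequalities involved.
The harder one requires turning a protocol for $N$ copies, with $N$ arbitrarily large, into an almost equally efficient protocol for $n$ copies, with $n$ independent of $N$.
A permutation-invariant operator on $N$ copies is a polynomial of degree $N$, and the logarithm of its modulus, divided by $N$, is a plurisubharmonic function which no longer refers to $N$.
Sections~\ref{Sec_Weights}--\ref{Sec_Models} reduce the theorem to the problem of realizing such a function by a polynomial of degree $n$, while retaining the positivity of both the operator and its partial transpose.
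The last two sections solve this problem.

The realization result is a quantitative matrix analogue of the description by Bergweiler and Eremenko \cite{BE} of the limits of polynomials with positive coefficients.
Its proof rests on H\"ormander's $L^2$ estimate \cite{Hor}.
Positivity comes from an approximate reproducing property, an idea due to Catlin and D'Angelo \cite{CD}; see also \cite{BBS}.
In contrast to \cite{CD}, the function to be realized is not smooth, two positivity conditions are imposed on the same polynomial, and all estimates have to be uniform.
The method also bounds the speed of convergence of the PPT relative entropy of entanglement.
This is Theorem~\ref{Thm_Relative} in Appendix~\ref{Sec_Relative}.
We make no claim about the cost under local operations and classical communication.

\section{The PPT entanglement cost}
\label{Sec_Cost}

Let $V=V_1\otimes V_2$ be a tensor product of Hermitian vector spaces with $d:=\dim V\geq 2$.
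Set
\[
  M:=\End(V)\quad\text{and}\quad m:=d^2-1.
\]
We write $\inner{X}{Y}:=\tr(X^*Y)$ for the Hilbert--Schmidt inner product, $\abs{X}$ for its norm, $\Abs{X}$ for the operator norm, and $\Abs{X}_1$ for the trace norm.
Scalars are identified with multiples of the identity, and logarithms are natural.
A \textbf{state} is an operator $\rho\geq0$ of trace one.
Fix a state $\rho\in M$ and set
\[
  x:=\rho^{1/2}\quad\text{and}\quad H:=-\tr(\rho\log\rho).
\]

\begin{definition}
  The \textbf{partial transpose} $\Gamma$ is the linear map given by $(X_1\otimes X_2)^\Gamma:=X_1\otimes X_2^t$ in a fixed orthonormal basis of $V_2$.
  On $V^{\otimes n}$ it transposes every copy of $V_2$.
  An operator $S$ is \textbf{PPT} if $S\geq0$ and $S^\Gamma\geq0$.
  A \textbf{PPT operation} is a trace-preserving linear map $\Lambda$ between the operators on two bipartite spaces such that $\Lambda$ and $\Gamma\Lambda\Gamma$ are completely positive.
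\end{definition}

The map $\Gamma$ preserves traces, adjoints, and the Hilbert--Schmidt inner product.

\begin{definition}
  Denote by $\Omega_r$ the projection onto $r^{-1/2}\sum_i e_i\otimes e_i\in\C^r\otimes\C^r$.
  The \textbf{PPT entanglement cost} $E_C(\rho)$ is the infimum of those $R$ for which there are integers $r_n\leq e^{nR}$ and PPT operations $\Lambda_n$ with
  \[
    \lim_{n\to\infty}\Abs{\Lambda_n(\Omega_{r_n})-\rho^{\otimes n}}_1=0.
  \]
\end{definition}

\begin{definition}
  For a Hermitian operator $\omega$ on $V^{\otimes n}$, set
  \[
    \kappa(\omega):=\min\{\tr S : S\geq0,\ -S^\Gamma\leq\omega^\Gamma\leq S^\Gamma\}.
  \]
  Furthermore, set
  \[
    \kappa_n(\rho):=\min\{\kappa(\omega):\omega\text{ is a state and }\Abs{\omega-\rho^{\otimes n}}_1\leq1\}.
  \]
\end{definition}

The function $\kappa$ was introduced in \cite{WW}.
It is a norm, is invariant under permutations of the copies, and satisfies $\kappa(\omega\otimes\omega')\leq\kappa(\omega)\kappa(\omega')$.
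Equality can fail \cite{LMR}.
The number $\kappa_n(\rho)\in[1,d^n]$ is the value of a semidefinite program.

\begin{prop}[\cite{APE,WW}]
  \label{Prop_OneShot}
  Let $\omega$ be a state.
  If $\omega=\Lambda(\Omega_r)$ for a PPT operation $\Lambda$, then $\kappa(\omega)\leq r$.
  Conversely, such a $\Lambda$ exists if $r\geq\kappa(\omega)+1$.
\end{prop}

\begin{proof}
  Denote by $P_\pm$ the projections onto the symmetric and antisymmetric tensors in $\C^r\otimes\C^r$.
  Since $\Omega_r^\Gamma=(P_+-P_-)/r$, the first assertion follows by taking $S=\Lambda(1/r)$.
  For the second, let $S$ be optimal, $G:=S/\tr S$, and $\Lambda(X):=\tr(X\Omega_r)\omega+\tr(X(1-\Omega_r))G$.
  Then
  \[
    r\,\Gamma\Lambda\Gamma(X)=\tr(XP_+)\bigl((r-1)G^\Gamma+\omega^\Gamma\bigr)+\tr(XP_-)\bigl((r+1)G^\Gamma-\omega^\Gamma\bigr),
  \]
  which is completely positive.
\end{proof}

In particular, $0\leq E_C(\rho)\leq\log d$.
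We can now state our result.

\begin{theorem}
  \label{Thm_Main}
  There is an absolute constant $c>0$ and a constant $C$, which can be computed from $d$, such that for every state $\rho$ on $V$ and every $n\geq1$
  \[
    \Bigl|E_C(\rho)-\frac1n\log\kappa_n(\rho)\Bigr|\leq Cn^{-c}.
  \]
\end{theorem}

\begin{cor}
  There is an algorithm which, given $\dim V_1$, $\dim V_2$, a state $\rho$ with entries in $\mathbf{Q}(i)$, and a rational $\eta>0$, returns $E_C(\rho)$ up to an error of at most $\eta$.
\end{cor}

\begin{proof}
  Choose $n$ with $Cn^{-c}\leq\eta/2$.
  For rational $t$, the assertion $\kappa_n(\rho)\leq t$ is a sentence in the decidable theory of real closed fields.
  Therefore, $\kappa_n(\rho)$ can be approximated by bisection.
\end{proof}

\begin{remark}
  The program defining $\kappa_n(\rho)$ can be restricted to permutation-invariant operators.
  For fixed $d$, the number of variables is then polynomial in $1/\eta$.
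  The exponent $c$ produced by the proof is small, and we do not claim that the algorithm is practical.
\end{remark}

The following conventions are in force from here on.
The letter $C$ denotes a positive constant which depends only on $d$ and may change from line to line.
We let $\eps\in(0,1/C]$ be a small parameter and set
\[
  \delta:=\eps\log(1/\eps).
\]
The letter $T$ denotes a quantity of the form $C\eps^{-j}$ with $j$ an absolute constant; it may also change from line to line.
In particular, ``for $n\geq T$'' means ``for all $n$ exceeding a suitable quantity of this form''.
No constant is obtained by a compactness argument.
Each is bounded explicitly in terms of $d$, absolute constants, and norms of fixed cut-off functions, and thus can be computed from $d$.

\section{Amplifying the overlap}
\label{Sec_Amplification}

Denote by $\Sym^nM\subset\End(V^{\otimes n})=M^{\otimes n}$ the algebra of operators commuting with the permutations of the copies.
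It is spanned by the operators $a^{\otimes n}$ with $a\in M$, and its dimension is at most $(n+1)^{d^2}$.
Its Hermitian elements will be called \textbf{symmetric}.

The next proposition turns a small overlap with $\rho^{\otimes n}$ into a good approximation.
It is a quantitative form of the strong converse, for which see \cite{AAEC}.
We include a proof because the uniform bound is needed.
It combines a polynomial filter, a device also used for strong converses in \cite{QQ}, with averaging over purifications, as in \cite{TWZ}.

\begin{prop}
  \label{Prop_Amplification}
  Let $0<\alpha\leq1/C$ and $(n+1)^{d^2}\leq e^{\alpha n}$.
  Let $\omega\geq0$ be a symmetric operator on $V^{\otimes n}$ with
  \[
    \tr\omega\leq1\quad\text{and}\quad\tr(\omega^{1/2}x^{\otimes n})\geq e^{-\alpha n}.
  \]
  There is a state $\omega'$ with
  \[
    \Abs{\omega'-\rho^{\otimes n}}_1\leq6e^{-\alpha n}\leq 1
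    \quad\text{and}\quad
    \kappa(\omega')\leq e^{Cn\sqrt\alpha\log(1/\alpha)}\kappa(\omega).
  \]
\end{prop}

\begin{proof}
  For $1\leq t\leq n$ there is a real polynomial $p$ of degree $O(\sqrt{nt})$ with $p(0)=1$ and $\abs{p(j)}\leq e^{-t}$ for $j=1,\dots,n$; the implied constant is absolute \cite{BCWZ,dW}.
  Take $t=4\alpha n$.
  Thus $\deg p\leq k:=\lceil Cn\sqrt\alpha\rceil\leq n$.

  For a unitary $U\in M$, denote by $\pi_U$ the orthogonal projection of $M$ onto the unit vector $xU$.
  Denote by $\mathcal N_U$ the operator on $M^{\otimes n}$ obtained by summing $1-\pi_U$ over the $n$ factors.
  Its spectrum lies in $\{0,\dots,n\}$ and its kernel is spanned by $(xU)^{\otimes n}$.
  Set
  \[
    \xi:=\omega^{1/2},\quad
    \xi_U:=p(\mathcal N_U)\xi,\quad
    \tilde\omega:=\int\xi_U\xi_U^*\,\rd U,\quad\text{and}\quad
    \beta:=\int\abs{\inner{\xi}{(xU)^{\otimes n}}}^2\,\rd U,
  \]
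  with $\rd U$ denoting the Haar probability measure.
  The vector $\xi_U$ differs from the projection of $\xi$ onto $(xU)^{\otimes n}$ by at most $e^{-4\alpha n}$.
  Therefore,
  \[
    \Abs{\tilde\omega-\beta\rho^{\otimes n}}_1\leq3e^{-4\alpha n}.
  \]
  The homogeneous polynomials of degree $n$ restrict to a translation-invariant space of functions on the unitary group.
  On such a space, the square of the supremum is at most the dimension times the mean square.
  Evaluating at $U=1$ gives $\beta\geq(n+1)^{-d^2}e^{-2\alpha n}\geq e^{-3\alpha n}$.
  Since $e^{\alpha n}\geq16$, it follows that $\tr\tilde\omega\geq\frac12e^{-3\alpha n}$ and that $\omega':=\tilde\omega/\tr\tilde\omega$ satisfies the first estimate.

  It remains to bound $\kappa(\tilde\omega)$.
  By a \textbf{string} we mean a tensor product of Weyl (clock and shift) unitaries, one on each copy of $V_1$ and of $V_2$.
  The maps $\zeta\mapsto P\zeta Q$, with $P$ and $Q$ strings, form an orthonormal basis of $\End(M^{\otimes n})$ with respect to the normalized trace.
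  The operator $p(\mathcal N_1)$ has norm at most one and is a sum of terms acting on at most $k$ factors.
  Hence,
  \[
    p(\mathcal N_1)\zeta=\sum c_{PQ}P\zeta Q\quad\text{with}\quad\sum\abs{c_{PQ}}^2\leq1.
  \]
  Here each pair $(P,Q)$ acts on at most $k$ copies, and there are at most $J:=(ed^4n/k)^k$ such pairs.
  Write $\mathbf U:=U^{\otimes n}$.
  Since $\mathcal N_U$ is conjugate to $\mathcal N_1$ via right multiplication by $\mathbf U$,
  \[
    \tilde\omega=\sum c_{PQ}\bar c_{P'Q'}\,P\xi R_{QQ'}\xi P'^*
    \quad\text{with}\quad
    R_{QQ'}:=\int\mathbf U^*QQ'^*\mathbf U\,\rd U.
  \]
  By Schur--Weyl duality, $R_{QQ'}$ is a linear combination of permutations.
  Therefore, it commutes with $\xi$, and $\xi R_{QQ'}\xi=R_{QQ'}\omega$.
  Moreover, it has norm at most one and acts on at most $2k$ copies.
  Thus the absolute values of its coefficients in the basis of strings sum to at most $d^{2k}$.
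  Consequently,
  \[
    \tilde\omega=\sum\tilde c_{PQ}P\omega Q^*\quad\text{with}\quad\sum\abs{\tilde c_{PQ}}\leq Jd^{2k}.
  \]

  Let $S$ be optimal for $\kappa(\omega)$.
  Decompose $P=P_1\otimes P_2$ and $Q=Q_1\otimes Q_2$ according to $V_1^{\otimes n}\otimes V_2^{\otimes n}$.
  Then $(P\omega Q^*)^\Gamma=W\omega^\Gamma W'^*$ with $W:=P_1\otimes\bar Q_2$ and $W':=Q_1\otimes\bar P_2$.
  Since $-S^\Gamma\leq\omega^\Gamma\leq S^\Gamma$, for $\abs{\lambda}=1$ the Hermitian part of $\lambda W\omega^\Gamma W'^*$ is at most
  \[
    \tfrac12\bigl(WS^\Gamma W^*+W'S^\Gamma W'^*\bigr).
  \]
  The partial transpose of this operator is an average of two unitary conjugates of $S$.
  Therefore, $\kappa(\tilde\omega)\leq Jd^{2k}\kappa(\omega)$.
  This implies the second estimate.
\end{proof}

One half of Theorem~\ref{Thm_Main} follows.

\begin{prop}
  \label{Prop_Upper}
  For every $n\geq1$,
  \[
    E_C(\rho)\leq\frac1n\log\kappa_n(\rho)+Cn^{-1/3}.
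  \]
\end{prop}

\begin{proof}
  We may assume $n\geq C$.
  Let $\omega$ be optimal for $\kappa_n(\rho)$.
  The Powers--St{\o}rmer inequality $\abs{A^{1/2}-B^{1/2}}^2\leq\Abs{A-B}_1$ \cite{PS} gives $\tr(\omega^{1/2}x^{\otimes n})\geq1/2$.
  Denote by $\omega_j$ the average of $\omega^{\otimes j}$ over all permutations of the $nj$ copies.
  We have $\kappa(\omega_j)\leq\kappa_n(\rho)^j$ and, since the square root is operator concave, $\tr(\omega_j^{1/2}x^{\otimes nj})\geq2^{-j}$.
  For large $j$, apply Proposition~\ref{Prop_Amplification} on $nj$ copies with $\alpha=1/n$, and then Proposition~\ref{Prop_OneShot}.
  The error tends to zero as $j\to\infty$.
  Numbers of copies not divisible by $n$ are dealt with by discarding copies.
\end{proof}

\section{Symbols and weights}
\label{Sec_Weights}

\begin{definition}
  The \textbf{symbol} of a symmetric operator $\sigma$ on $V^{\otimes n}$ is the polynomial
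  \[
    \sigma[X]:=\tr(\sigma X^{\otimes n})\quad\text{for }X\in M.
  \]
  A \textbf{kernel} is a function $k(a,b)$ on $M\times M$ which is a homogeneous polynomial of degree $n$ in each of $a$ and $\bar b$ and satisfies $k(b,a)=\overline{k(a,b)}$.
  Equivalently, it is a Hermitian form on $\Sym^nM$ evaluated on $a^{\otimes n}$ and $b^{\otimes n}$.
  We write $k\geq0$ if this form is positive semidefinite.
  Set
  \[
    k_\sigma(a,b):=\sigma[ab^*].
  \]
\end{definition}

The symbols are precisely the homogeneous polynomials $q$ of degree $n$ with $q(X^*)=\overline{q(X)}$.
We have $\sigma[1]=\tr\sigma$ and $\sigma^\Gamma[X]=\sigma[X^\Gamma]$.
The kernel $k_\sigma$ corresponds to the form $\zeta\mapsto\tr(\sigma\zeta\zeta^*)$.
Since the spectral projections of $\sigma$ lie in $\Sym^nM$,
\[
  \sigma\geq0\quad\text{if and only if}\quad k_\sigma\geq0.
\]

For $X,A,B\in M$, write
\[
  X\prec(A,B)\quad\text{if}\quad\begin{pmatrix}A&X\\X^*&B\end{pmatrix}\geq0.
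\]
Equivalently, $A,B\geq0$ and $X=A^{1/2}DB^{1/2}$ with $\Abs{D}\leq1$.
This relation is preserved by sums and by completely positive maps.
In particular, for all $a,b,E\in M$,
\begin{equation}
  \label{Eq_Perturb}
  ab^*+E\prec(aa^*+\eta,\,bb^*+\eta)\quad\text{if}\quad\abs{E}\leq\eta.
\end{equation}
If $\tau$ and $S$ are symmetric and $-S\leq\tau\leq S$, then $\tau=S^{1/2}D'S^{1/2}$ with $\Abs{D'}\leq1$.
Thus the Cauchy--Schwarz inequality gives
\begin{equation}
  \label{Eq_CS}
  \abs{\tau[X]}^2\leq S[A]\,S[B]\quad\text{whenever}\quad X\prec(A,B).
\end{equation}

\begin{definition}
  A \textbf{potential} is a plurisubharmonic function $v\colon M\to[-\infty,\infty)$, not identically $-\infty$, such that $e^v$ is continuous and $v(\lambda X)=v(X)+\log\abs{\lambda}$ for $\lambda\in\C$.
  For $\eta>0$, set
  \[
    v_\eta(X):=\max\{v(X+E):\abs{E}\leq\eta\abs{X}\}.
  \]
  A \textbf{weight} is a potential $\varphi$ with $\varphi(X^*)=\varphi(X)$ and
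  \[
    2\varphi(X)\leq\varphi(A)+\varphi(B)\quad\text{whenever}\quad X\prec(A,B).
  \]
  It is a \textbf{PPT weight} if $\varphi\circ\Gamma$ is a weight as well.
\end{definition}

\begin{example}
  \label{Ex_Weights}
  If $\sigma\geq0$ is a non-zero symmetric operator on $V^{\otimes N}$, then $\frac1N\log\abs{\sigma[\,\cdot\,]}$ is a weight by \eqref{Eq_CS}.
  It is PPT if $\sigma$ is.
  In particular, $\log\abs{\tr X}$ is a PPT weight.
  By H\"older's inequality for Schatten norms, so is $\log\abs{X}$.
  Maxima and convex combinations of (PPT) weights are (PPT) weights.
\end{example}

\begin{prop}
  \label{Prop_Weights}
  Every weight $\varphi$ has the following properties:
  \begin{enumerate}
  \item[(1)] $\varphi(A)\leq\varphi(B)$ if $0\leq A\leq B$, and $\varphi(X)\leq\varphi(1)+\log\Abs{X}$. In particular, $\varphi(1)$ is finite.
  \item[(2)] $\varphi_\eta(X)\geq\varphi(1)+\log(\eta\abs{X}/\sqrt d)$.
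  \item[(3)] The function $a\mapsto\varphi(aa^*)$ is plurisubharmonic.
  \end{enumerate}
\end{prop}

\begin{proof}
  (1) holds because $A\prec(B,B)$ and $X\prec(\Abs{X},\Abs{X})$.

  The maximum principle for $t\mapsto\varphi(1+tX)$ and homogeneity give $\max_{\abs{t}=s}\varphi(X+t)\geq\varphi(1)+\log s$.
  This proves (2).

  For $a,z\in M$, the function $t\mapsto\varphi((a+tz)(a+\bar tz)^*)$ is subharmonic.
  It is bounded above by the mean of the values of $b\mapsto\varphi(bb^*)$ at $a+tz$ and $a+\bar tz$.
  Averaging over $\abs{t}=1$ proves (3).
\end{proof}

The central step in the proof of Theorem~\ref{Thm_Main} is the following converse of Example~\ref{Ex_Weights}.
Its point is that the threshold for $n$ does not depend on the weight.

\begin{prop}
  \label{Prop_Realization}
  Let $n\geq T$.
  For every weight $\varphi$ with $\varphi(1)=0$ there is a symmetric operator $\sigma$ on $V^{\otimes n}$ such that the following hold:
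  \begin{enumerate}
  \item[(1)]
    For every $X\in M$,
    \[
      \abs{\sigma[X]}\leq e^{n(\varphi_{C\eps}(X)+C\delta)}.
    \]
    In particular, $\tr\sigma\leq e^{C\delta n}$.
  \item[(2)]
    We have $k_\sigma+k\geq0$ for every kernel $k$ satisfying
    \[
      \abs{k(a,b)}^2\leq e^{n(\varphi(aa^*+\eps)+\varphi(bb^*+\eps))}\quad\text{for}\quad\abs{a}=\abs{b}=1.
    \]
    In particular, $\sigma\geq0$.
  \item[(3)]
    If $\varphi$ is PPT, then (2) also holds with $\sigma^\Gamma$ and $\varphi\circ\Gamma$ in place of $\sigma$ and $\varphi$.
    In particular, $\sigma$ is PPT.
  \end{enumerate}
\end{prop}

We call $\sigma$ an \textbf{$\eps$--realization} of $\varphi$.
It is constructed in Sections~\ref{Sec_Construction} and~\ref{Sec_Positivity}.

\section{Polynomial approximation}
\label{Sec_Approximation}

The following consequence of H\"ormander's estimate will be used twice.

\begin{prop}
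  \label{Prop_Hormander}
  Let $\ell$ be a linear form on $M$ with $1\leq\abs{\ell}\leq\sqrt d$, let $\Psi$ be a potential, let $\gamma>0$, and let $n\geq3/\eps$.
  Let $\chi\colon\{\ell=1\}\to[0,1]$ be smooth and supported in $\{\abs{X}\leq2\}$.
  Let $G$ be holomorphic near $\supp\chi$ and suppose that
  \[
    \abs{G}\leq e^{n((1-\eps)\Psi-\gamma)}\quad\text{on}\quad\supp\rd\chi.
  \]
  Denote by $q_0$ the extension of $\chi G$ to $M$ which is homogeneous of degree $n$ and vanishes on $\ker\ell$.
  There is a homogeneous polynomial $q$ of degree $n$ such that
  \[
    \abs{q(X)-q_0(X)}\leq Cn^m\Abs{\rd\chi}_{L^\infty}\,e^{-\gamma n}\,\abs{\ell(X)}^{\eps n-2}\abs{X}^2\,e^{(1-\eps)n\Psi_{1/n}(X)}.
  \]
\end{prop}

\begin{proof}
  By \cite[Theorem 4.4.2]{Hor}, if $\psi$ is plurisubharmonic on $\C^m$ and $\beta$ is a $\bar\partial$--closed $(0,1)$--form, then $\bar\partial w=\beta$ has a solution with
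  \[
    \int\abs{w}^2e^{-\psi}(1+\abs{z}^2)^{-2}\leq\int\abs{\beta}^2e^{-\psi},
  \]
  provided the right-hand side is finite.
  Identify $\{\ell=1\}$ isometrically with $\C^m$, taking the point closest to $0$ as the origin.
  Then $1+\abs{z}^2$ is comparable to $\abs{X}^2$.
  Take $\psi=2(1-\eps)n\Psi$ and $\beta=G\bar\partial\chi$.
  The right-hand side is at most $C\Abs{\rd\chi}_{L^\infty}^2e^{-2\gamma n}$, and $q:=\chi G-w$ is entire.
  The interior estimate
  \[
    \abs{w(X)}\leq Cs^{-m}\Abs{w}_{L^2(B_s(X))}+Cs\Abs{\bar\partial w}_{L^\infty(B_s(X))}
  \]
  follows from the Bochner--Martinelli formula applied to a cut-off of $w$.
  With $s=\abs{X}/n$ it gives the asserted bound on $\{\ell=1\}$.
  Since $\Psi-\log\abs{\,\cdot\,}$ is bounded above, $q$ is a polynomial of degree at most $(1-\eps)n+2<n$.
  Homogenize it to degree $n$.
\end{proof}

The first application locates the spectrum of a realization as seen by $\rho^{\otimes n}$.

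\begin{prop}
  \label{Prop_Spectrum}
  Let $\theta$ be a weight with $\theta(1)=0$ and let $t\geq0$.
  Suppose that there is a potential $v$ with
  \[
    v(a)\leq\log\abs{a},\quad 2v(a)\leq\theta(aa^*)+t,\quad\text{and}\quad v(x)\geq-\eps^3.
  \]
  Let $n\geq T$ and let $\sigma$ be an $\eps$--realization of $\theta$ on $V^{\otimes n}$.
  The spectral projection $\Pi$ of $\sigma$ for the interval $[0,e^{-n(t+C\delta)}]$ satisfies
  \[
    \tr(\Pi\rho^{\otimes n})\leq\eps.
  \]
\end{prop}

\begin{proof}
  Define the potential $\Psi(a):=\max_U v(Ua)$, with $U$ ranging over the unitary transformations of the Hermitian vector space $M$ with $\Abs{U-1}\leq\eps/2$.
  If $\abs{E}\leq\eps$, then $(a+E)(a+E)^*\leq(1+\eps)(aa^*+\eps)$.
  Therefore,
  \begin{equation}
    \label{Eq_PsiUpper}
    2\Psi_{1/n}(a)\leq\min\{2/n,\ \theta(aa^*+\eps)+t+\eps\}\quad\text{for}\quad\abs{a}=1.
  \end{equation}
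  If $z\perp x$ and $\abs{z}\leq\eps/2$, then one of these $U$ rotates $x+z$ to $\abs{x+z}x$.
  Therefore,
  \begin{equation}
    \label{Eq_PsiLower}
    \Psi(x+z)\geq\log\abs{x+z}-\eps^3.
  \end{equation}

  Set $\ell:=\inner{x}{\cdot\,}$.
  Let $\chi(x+z)$ be a cut-off function which equals one for $\abs{z}\leq\eps/4$ and vanishes for $\abs{z}\geq\eps/2$.
  By \eqref{Eq_PsiLower}, Proposition~\ref{Prop_Hormander} applies with $G=1$ and $\gamma=\eps^2/64$.
  On the unit sphere, $\abs{q_0-\ell^n}\leq(1+\eps^2/16)^{-n/2}\leq e^{-\gamma n}$.
  Moreover, there $\abs{q_0}\leq1$, and $\Psi\geq-\eps^3$ wherever $q_0\neq0$.
  Combining this with \eqref{Eq_PsiUpper} and $\theta(aa^*+\eps)\geq\log\eps$ yields, for $\abs{a}=1$ and $n\geq T$,
  \[
    \abs{q(a)-\ell(a)^n}\leq e^{-\gamma n/2}
    \quad\text{and}\quad
    \abs{q(a)}^2\leq e^{n(\theta(aa^*+\eps)+t+C_1\delta)}
  \]
  with $C_1$ depending only on $d$.

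  Write $q(a)=\inner{\xi}{a^{\otimes n}}$ with $\xi\in\Sym^nM$.
  By Schur's lemma, $\abs{\xi-x^{\otimes n}}^2$ equals $\dim\Sym^nM$ times the mean of $\abs{q-\ell^n}^2$ over the unit sphere.
  Thus the first estimate gives $\abs{\xi-x^{\otimes n}}\leq e^{-\gamma n/4}$.
  By the second, Proposition~\ref{Prop_Realization}(2) applies to $k(a,b)=-e^{-n(t+C_1\delta)}q(a)\overline{q(b)}$; that is:
  \[
    \abs{\inner{\xi}{\zeta}}^2\leq e^{n(t+C_1\delta)}\tr(\sigma\zeta\zeta^*)\quad\text{for every}\quad\zeta\in\Sym^nM.
  \]
  Define $\Pi$ using $C=C_1+1$.
  Take $\zeta=\Pi x^{\otimes n}$ and set $p:=\tr(\Pi\rho^{\otimes n})=\abs{\zeta}^2=\inner{x^{\otimes n}}{\zeta}$.
  We obtain
  \[
    p-e^{-\gamma n/4}\sqrt p\leq\abs{\inner{\xi}{\zeta}}\leq e^{-\delta n/2}\sqrt p.
  \]
  For $n\geq T$ this implies $p\leq\eps$.
\end{proof}

\section{Changing the number of copies}
\label{Sec_Models}

In this section we deduce Theorem~\ref{Thm_Main} from Proposition~\ref{Prop_Realization}.
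The following notion records what remains of a protocol once the number of copies is forgotten.

\begin{definition}
  \label{Def_Model}
  A \textbf{model} for $\rho$ with \textbf{tolerance} $\eta>0$ consists of a weight $\theta$ with $\theta(1)=0$, a PPT weight $\varphi$, and a potential $v$ such that the following hold:
  \begin{enumerate}
  \item[(1)] $2\theta(X^\Gamma)\leq\varphi(A^\Gamma)+\varphi(B^\Gamma)$ whenever $X\prec(A,B)$.
  \item[(2)] $v(a)\leq\log\abs{a}$ and $2v(a)\leq\theta(aa^*)+H+\eta$ for every $a\in M$.
  \item[(3)] $v(x)\geq-\eta$.
  \end{enumerate}
  Its \textbf{price} is $\varphi(1)$.
\end{definition}

\begin{prop}
  \label{Prop_ProtocolToModel}
  For every $\eta>0$ there is a model for $\rho$ with tolerance $\eta$ and price at most $E_C(\rho)+\eta$.
\end{prop}

\begin{proof}
  By Proposition~\ref{Prop_OneShot}, there are states $\omega_N$ and operators $S_N\geq0$ with
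  \[
    \Abs{\omega_N-\rho^{\otimes N}}_1\to0,\quad
    -S_N^\Gamma\leq\omega_N^\Gamma\leq S_N^\Gamma,\quad\text{and}\quad
    \tr S_N\leq e^{N(E_C(\rho)+\eta)}.
  \]
  After averaging over permutations, both are symmetric.
  Denote by $\Pi$ the spectral projection of $\omega_N$ for $[e^{-N(H+\eta)},1]$.
  Set
  \[
    \theta:=\frac1N\log\abs{\omega_N[\,\cdot\,]},\quad
    \varphi:=\frac1N\log\abs{S_N[\,\cdot\,]},\quad\text{and}\quad
    v(a):=\frac1N\log\abs{\inner{\Pi x^{\otimes N}}{a^{\otimes N}}}.
  \]
  Condition (1) is \eqref{Eq_CS} for $\omega_N^\Gamma$ and $S_N^\Gamma$.
  Condition (2) holds because
  \[
    e^{2Nv(a)}\leq\abs{\Pi a^{\otimes N}}^2=\Pi[aa^*],\quad \Pi\leq1,\quad\text{and}\quad\Pi\leq e^{N(H+\eta)}\omega_N.
  \]
  Denote by $Q$ the spectral projection of $\rho^{\otimes N}$ for $[e^{-N(H+\eta/2)},1]$.
  Its rank is at most $e^{N(H+\eta/2)}$; hence, $\tr(Q\omega_N)\leq\tr(\Pi\omega_N)+e^{-N\eta/2}$.
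  By the law of large numbers, $\tr(Q\rho^{\otimes N})\to1$.
  It follows that $e^{Nv(x)}=\tr(\Pi\rho^{\otimes N})\to1$.
  Thus (3) holds for large $N$.
\end{proof}

\begin{prop}
  \label{Prop_ModelToProtocol}
  If $(\theta,\varphi,v)$ is a model for $\rho$ with tolerance $\eps^3$, then for $n\geq T$
  \[
    \frac1n\log\kappa_n(\rho)\leq\varphi(1)+C\eps^{1/3}.
  \]
\end{prop}

\begin{proof}[Proof assuming Proposition~\ref{Prop_Realization}]
  Denote by $C_1$ the constant in Proposition~\ref{Prop_Realization}(1).
  Let $\omega$ be an $\eps$--realization of $\theta$.
  Let $S$ be $e^{n\varphi(1)}$ times a $C_1\eps$--realization of $\varphi-\varphi(1)$.
  By \eqref{Eq_Perturb} and Definition~\ref{Def_Model}(1), for $\abs{a}=\abs{b}=1$,
  \[
    \abs{\omega^\Gamma[ab^*]}^2\leq\exp n\Bigl(\varphi\bigl((aa^*+C_1\eps)^\Gamma\bigr)+\varphi\bigl((bb^*+C_1\eps)^\Gamma\bigr)+2C_1\delta\Bigr).
  \]
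  Therefore, Proposition~\ref{Prop_Realization}(3) gives $\pm\omega^\Gamma\leq e^{C_1\delta n}S^\Gamma$.
  Since $S\geq0$,
  \[
    \kappa(\omega)\leq e^{n(\varphi(1)+C\delta)}.
  \]

  Proposition~\ref{Prop_Spectrum} with $t=H+\eps^3$ provides a projection $\Pi$ with
  \[
    \omega^{1/2}\geq e^{-n(H+C\delta)/2}(1-\Pi)\quad\text{and}\quad\tr(\Pi\rho^{\otimes n})\leq\eps.
  \]
  Denote by $Q$ the spectral projection of $\rho^{\otimes n}$ for $[0,e^{-n(H-\eps)}]$.
  Since $\tr(\rho(\log\rho)^2)\leq C$, Chebyshev's inequality gives $\tr(Q\rho^{\otimes n})\geq1-\eps$ for $n\geq T$.
  Moreover, $x^{\otimes n}\geq e^{n(H-\eps)/2}Q\rho^{\otimes n}$.
  Consequently,
  \[
    \tr(\omega^{1/2}x^{\otimes n})\geq e^{-C\delta n}\tr\bigl((1-\Pi)Q\rho^{\otimes n}\bigr)\geq(1-2\eps)e^{-C\delta n}.
  \]
  Since $\tr\omega\leq e^{C\delta n}$, Proposition~\ref{Prop_Amplification} applies to $\omega/\max\{1,\tr\omega\}$ with $\alpha=C\delta$.
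  The assertion follows, because $\sqrt\alpha\log(1/\alpha)\leq C\eps^{1/3}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_Main} assuming Proposition~\ref{Prop_Realization}]
  By the preceding two propositions, there are $C_2=C_2(d)$ and an absolute constant $j\geq1$ such that
  \[
    \frac1n\log\kappa_n(\rho)\leq E_C(\rho)+C\eps^{1/3}\quad\text{whenever}\quad n\geq C_2\eps^{-j}.
  \]
  For $n\geq C$, take $\eps=(C_2/n)^{1/j}$.
  For smaller $n$, use that both $E_C(\rho)$ and $\frac1n\log\kappa_n(\rho)$ lie in $[0,\log d]$.
  Together with Proposition~\ref{Prop_Upper}, this proves the theorem with $c=1/(3j)$.
\end{proof}

\begin{remark}
  Propositions~\ref{Prop_Upper}, \ref{Prop_ProtocolToModel}, and~\ref{Prop_ModelToProtocol} also give a formula for $E_C(\rho)$ in which no tensor power appears: it is the limit, as $\eta\to0$, of the infimum of the prices of the models with tolerance $\eta$.
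\end{remark}

\section{Construction of $\sigma$}
\label{Sec_Construction}

Let $\varphi$ be a weight with $\varphi(1)=0$.
We smooth $\varphi$ in the Hermitian directions, approximate the result near the set of states by a holomorphic function $g$, and correct $e^{ng}$ to a polynomial.

Set $\bA:=\{X\in M:\tr X=1\}$, and denote by $\bA_\R\cong\R^m$ its set of Hermitian elements.
The points of $\bA$ are written as $X+iY$ with $X\in\bA_\R$ and $Y$ Hermitian and trace-free.
Denote by $\mathcal D\subset\bA_\R$ the set of states.
Set $K:=\mathcal D\cup\mathcal D^\Gamma$ if $\varphi$ is PPT, and $K:=\mathcal D$ otherwise.
Denote by $K_s$ the closed $s$--neighborhood of $K$ in $\bA_\R$.
Observe that $\abs{X}\leq1$ on $K$ and $\abs{X}\geq d^{-1/2}$ on $\bA$.

\subsection{Regularizing the weight}

Rescale a fixed smooth probability density to obtain a density $\mu$ on the trace-free Hermitian matrices which is supported in $\{\abs{Z}\leq\eps\}$.
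For $X\in M$, set
\begin{align*}
  u(X)&:=\max\{\varphi(X+4\eps\tr X),\ \log\abs{\eps\tr X}\},\\
  \tilde u(X)&:=\int u(X+Z\tr X)\mu(Z)\,\rd Z,\\
  \Psi(X)&:=\frac{(1-2\eps)\tilde u(X)+\eps\log\abs{X}}{1-\eps},\quad\text{and}\\
  \Phi(X)&:=(1-\eps)\Psi(X)+\eps\log\abs{\tr X}.
\end{align*}
For $\abs{Z}\leq\eps$, the map $X\mapsto X+(4\eps+Z)\tr X$ and its conjugate by $\Gamma$ are completely positive.
Therefore, all four functions are weights, and they are PPT if $\varphi$ is.
By Proposition~\ref{Prop_Weights}(1), $\log\eps\leq u\leq\log(\abs{\,\cdot\,}+1)$ on $\bA$, and
\begin{equation}
  \label{Eq_PhiLower}
  \Phi(A)\geq\varphi(A+\eps)-C\eps\quad\text{for}\quad A\in K.
\end{equation}
By Proposition~\ref{Prop_Weights}(2), for $n\geq1/\eps$ we have $\tilde u_{1/n}\leq\varphi_{C\eps}$ and
\begin{equation}
  \label{Eq_PhiUpper}
  \begin{gathered}
    \max\{\log\abs{X},\log\abs{\tr X}\}\leq\varphi_{C\eps}(X)+C\log(1/\eps),\\
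    \max\{\Phi(X),\Psi_{1/n}(X)\}\leq\varphi_{C\eps}(X)+C\delta.
  \end{gathered}
\end{equation}

The restriction $f:=\Phi|_{\bA_\R}$ is smooth.
On $\{\abs{X}\leq3\}$, its derivatives up to order three are bounded by $T$.
No smoothing has taken place in the imaginary directions.
Nevertheless, there is a one-sided Taylor expansion.

\begin{prop}
  \label{Prop_Taylor}
  For $X\in K_\eps$ and $\abs{Y}\leq1$,
  \[
    \Phi(X+iY)\geq f(X)-\frac12\nabla^2f(X)(Y,Y)+\frac{\eps}{16d}\abs{Y}^2-T\abs{Y}^4.
  \]
\end{prop}

\begin{proof}
  We first show that
  \begin{equation}
    \label{Eq_Quadratic}
    u(X'+iY)\leq u(X')+\abs{Y}^2/\eps^2\quad\text{for}\quad X'\in K_{3\eps}.
  \end{equation}
  Replacing $\varphi$ by $\varphi\circ\Gamma$ if necessary, we may assume that $X'$ is within $3\eps$ of $\mathcal D$.
  Then $A:=X'+4\eps\geq\eps$.
  Since
  \[
    (A+iY)A^{-1}(A-iY)=A+YA^{-1}Y\leq(1+\abs{Y}^2/\eps^2)A,
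  \]
  the Schur complement criterion gives $A+iY\prec((1+\abs{Y}^2/\eps^2)A,A)$.
  This implies \eqref{Eq_Quadratic}.

  Now let $\abs{Y}=1$.
  For a smooth, compactly supported probability density $\nu$ on $\bA_\R$, set
  \[
    I_\nu(t):=\int u(X'+itY)\nu(X')\,\rd X'
    \quad\text{and}\quad
    J_\nu(t):=\int u(X'+itY)\,\partial_Y^2\nu(X')\,\rd X'.
  \]
  Both functions are continuous and even.
  Since $u$ is subharmonic on the complex lines in the direction $Y$, we have $I_\nu''+J_\nu\geq0$ in the sense of distributions.
  An even convex function is minimal at zero.
  Therefore,
  \begin{equation}
    \label{Eq_Convex}
    I_\nu(t)\geq I_\nu(0)-\int_0^t(t-s)J_\nu(s)\,\rd s.
  \end{equation}

  We use this twice.
  First, let $\nu_1$ be a rescaled bump function supported in $B_{2\eps}(X)$ with $\nu_1\geq\eps^{-m}/C$ on $B_\eps(X)$.
  Then $\abs{J_{\nu_1}}\leq T$ on $[-1,1]$; hence, $I_{\nu_1}(t)\geq I_{\nu_1}(0)-Tt^2$.
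  Together with the pointwise upper bound \eqref{Eq_Quadratic}, this gives
  \[
    \int\abs{u(X'+itY)-u(X')}\,\nu_1(X')\,\rd X'\leq Tt^2\quad\text{for}\quad\abs{t}\leq1.
  \]
  Second, let $\nu_2:=\mu(\,\cdot-X)$.
  Since $\abs{\partial_Y^2\nu_2}\leq T\nu_1$, the last estimate shows that $\abs{J_{\nu_2}(t)-\partial_Y^2\tilde u(X)}\leq Tt^2$.
  Thus \eqref{Eq_Convex} yields
  \[
    \tilde u(X+itY)\geq\tilde u(X)-\frac{t^2}{2}\partial_Y^2\tilde u(X)-Tt^4.
  \]

  Finally, since $\abs{X+itY}^2=\abs{X}^2+t^2$,
  \[
    \log\abs{X+itY}\geq\log\abs{X}-\frac{t^2}{2}\partial_Y^2\log\abs{X}+t^2\,\frac{\abs{X}^2-\inner{X}{Y}^2}{\abs{X}^4}-Ct^4.
  \]
  As $Y$ is trace-free, $\inner{X}{Y}^2\leq\abs{X}^2-1/d$.
  As $\abs{X}\leq2$, the fraction is at least $1/(16d)$.
  Adding $1-2\eps$ times the estimate for $\tilde u$ to $\eps$ times this one proves the assertion.
\end{proof}

\subsection{A holomorphic phase}

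Choose $h\colon\bA_\R\to[0,1]$ which vanishes on $K_{\eps/4}$, equals one outside $K_{\eps/2}$, and satisfies $\Abs{h}_{C^3}\leq T$.
Choose a compactly supported $F\colon\bA_\R\to\R$ with $\Abs{F}_{C^3}\leq T$ and
\[
  F=f-h^4\quad\text{on}\quad\{\abs{X}\leq2\}.
\]

\begin{prop}
  \label{Prop_Phase}
  There is a $T_0\geq1$ of the form $C\eps^{-j}$, with $j$ an absolute constant, such that for every $r\in(0,1]$ there is an entire function $g$ on $\bA$, real on $\bA_\R$, with the following properties:
  \begin{enumerate}
  \item[(1)] The derivatives of $g$ up to order three are bounded by $T_0$ on $\{\abs{Y}\leq r\}$.
  \item[(2)] On $K$, $\abs{\nabla^i(g|_{\bA_\R}-f)}\leq T_0r^{3-i}$ for $i=0,1,2$.
  \item[(3)] For $X\in K_\eps$ and $\abs{Y}\leq r$,
    \[
      \Re g(X+iY)\leq\Phi(X+iY)-\frac{\eps}{16d}\abs{Y}^2-\frac12h(X)^4+T_0r^3.
    \]
  \end{enumerate}
\end{prop}

\begin{proof}
  We use the analytic smoothing of Jackson, Moser, and Zehnder; cf.\ \cite[Section 3]{Sal}.
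  Let $\varrho$ be a function on $\R^m$ whose Fourier transform is real, even, smooth, compactly supported, and equal to one near the origin.
  Then $\varrho$ is entire, and the functions $\varrho(\,\cdot+iy')$ with $\abs{y'}\leq1$ are bounded in the Schwartz space.
  Moreover, $\int p(-y)\varrho(y+iy')\,\rd y=p(iy')$ for every polynomial $p$.
  Let $g$ be the convolution of $F$ with $r^{-m}\varrho(\,\cdot/r)$; that is:
  \[
    g(X+iY)=\int F(X-ry)\,\varrho(y+iY/r)\,\rd y.
  \]
  Derivatives of $g$ can be put on $F$.
  This proves (1).
  Expanding $F$ and its derivatives at $X$ proves (2), as well as
  \[
    \Bigl|\Re g(X+iY)-F(X)+\frac12\nabla^2F(X)(Y,Y)\Bigr|\leq Tr^3\quad\text{for}\quad\abs{Y}\leq r.
  \]
  Since $\abs{\nabla^2(h^4)(Y,Y)}\leq Th^2r^2\leq h^4+T^2r^4$, (3) follows from Proposition~\ref{Prop_Taylor}.
\end{proof}

From now on, fix
\[
  r:=\frac{\eps}{C_0T_0}\quad\text{and}\quad\gamma:=\frac{\eps r^2}{100d}
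\]
with $C_0=C_0(d)$ large.
Every smallness condition on $r$ needed below has the form $CT_0r\leq\eps$ and is met by this choice.
In particular, $r\leq\eps/2$ and $T_0r^3\leq\gamma/4$.
Both $1/r$ and $1/\gamma$ are bounded by $T$.

\subsection{The polynomial}

Set
\[
  \mathcal U:=\{X+iY:X\in K_\eps,\ \abs{Y}\leq r\}
  \quad\text{and}\quad
  \mathcal U':=\{X+iY:X\in K_{\eps/2},\ \abs{Y}\leq r/2\}.
\]
Choose a smooth $\chi\colon\bA\to[0,1]$ which is even in $Y$, is supported in $\mathcal U$, equals one on $\mathcal U'$, and satisfies $\abs{\rd\chi}\leq T$.
On $\supp\rd\chi$, either $\abs{Y}\geq r/2$ or $h(X)=1$.
Thus Proposition~\ref{Prop_Phase}(3) gives $\Re g\leq\Phi-\gamma$ there.

Since $\Phi=(1-\eps)\Psi$ on $\bA$, Proposition~\ref{Prop_Hormander} applies with $\ell=\tr$ and $G=e^{ng}$.
We obtain a polynomial $q$ such that, for every $X\in M$,
\begin{align}
  \label{Eq_Main}
  \abs{q_0(X)}&\leq e^{n(\Phi(X)+T_0r^3)}\quad\text{and}\\
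  \label{Eq_Error}
  \abs{q(X)-q_0(X)}&\leq Tn^me^{-\gamma n}\abs{\tr X}^{\eps n-2}\abs{X}^2e^{(1-\eps)n\Psi_{1/n}(X)}.
\end{align}
We have $q_0(X^*)=\overline{q_0(X)}$, and the right-hand side of \eqref{Eq_Error} is invariant under $X\mapsto X^*$.
Therefore, we may replace $q(X)$ by $\frac12(q(X)+\overline{q(X^*)})$.
Then $q$ is the symbol of a symmetric operator $\sigma_0$.
By \eqref{Eq_PhiUpper}, \eqref{Eq_Main}, and \eqref{Eq_Error}, for $n\geq T$
\begin{equation}
  \label{Eq_SymbolBound}
  \abs{\sigma_0[X]}\leq e^{n(\varphi_{C\eps}(X)+C\delta)}.
\end{equation}
The operator $\sigma$ will be a multiple of $\sigma_0$.

\section{Positivity}
\label{Sec_Positivity}

Denote by $\bS\subset M$ the unit sphere with its invariant probability measure.
For $a\in\bS$, set $\psi(a):=g(aa^*)$.
Set
\[
  \mathcal H:=\{pe^{-n\psi/2}:p\text{ is a homogeneous polynomial of degree }n\}\subset L^2(\bS).
\]
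For a kernel $k$, set
\[
  \hat k(a,b):=k(a,b)e^{-n(\psi(a)+\psi(b))/2},
\]
and regard $\hat k$ as an integral operator on $L^2(\bS)$.
It is self-adjoint and its range is contained in $\mathcal H$.
Therefore, $k\geq0$ if and only if $\hat k\geq0$ on $\mathcal H$.

\begin{prop}
  \label{Prop_Coercive}
  For $n\geq T$, we have $\hat k_{\sigma_0}\geq e^{-\eps n}$ on $\mathcal H$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{Prop_Realization} assuming Proposition~\ref{Prop_Coercive}]
  Let $k$ be as in Proposition~\ref{Prop_Realization}(2).
  By \eqref{Eq_PhiLower} and Proposition~\ref{Prop_Phase}(2), $\abs{\hat k(a,b)}\leq e^{C_1\eps n}$ with $C_1=C_1(d)$.
  The same bound holds for the operator norm of $\hat k$.
  Therefore,
  \[
    \sigma:=e^{(C_1+1)\eps n}\sigma_0
  \]
  satisfies (2).
  It satisfies (1) by \eqref{Eq_SymbolBound}.

  Suppose that $\varphi$ is PPT.
  The above and the proof of Proposition~\ref{Prop_Coercive} use only the following: $\Psi$ is a weight, the bounds on $f$, Proposition~\ref{Prop_Phase}(1) and (2), $\chi=1$ on $\mathcal U'$, and the estimates \eqref{Eq_PhiLower}, \eqref{Eq_Main}, and \eqref{Eq_Error}.
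  The map $\Gamma$ is a complex linear isometry preserving $\bA_\R$ and $K$, and $\Psi\circ\Gamma$ is a weight.
  Hence, all of these statements persist if $\varphi$, $\Psi$, $\Phi$, $g$, $\chi$, and $q$ are composed with $\Gamma$.
  Since $q\circ\Gamma$ is the symbol of $\sigma_0^\Gamma$, this proves (3).
\end{proof}

\subsection{Proof of Proposition~\ref{Prop_Coercive}}

For $a,b\in\bS$, write $A:=aa^*$ and $B:=bb^*$, and set
\[
  k_0(a,b):=q_0(ab^*)e^{-n(\psi(a)+\psi(b))/2}.
\]
Unless $b\perp a$, there is a unique $z\perp a$ such that $b$ is a multiple of $a+z$.
We have
\[
  \abs{\tr ab^*}^2=(1+\abs{z}^2)^{-1}.
\]
In particular, $\abs{z}$ is symmetric in $a$ and $b$.
If $b\perp a$, then we set $\abs{z}:=\infty$.
Set $R:=n^{-2/5}$.
For $n\geq T$, we have $R\leq r/10$.

\begin{step}
  We have $\abs{\hat k_{\sigma_0}-k_0}\leq e^{-\gamma n/2}$.
\end{step}

By \eqref{Eq_Perturb}, $2\Psi_{1/n}(ab^*)\leq\Psi(A+1/n)+\Psi(B+1/n)$.
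By homogeneity, the bound on $\nabla f$, and Proposition~\ref{Prop_Phase}(2),
\[
  (1-\eps)\Psi(A+1/n)\leq f(A)+T/n\leq\psi(a)+\gamma/4+T/n.
\]
The same holds for $B$.
Since $\abs{\tr ab^*}\leq1$ and $\abs{ab^*}\leq1$, \eqref{Eq_Error} bounds the difference by $Tn^me^{T}e^{-3\gamma n/4}$.
For $n\geq T$, this is at most $e^{-\gamma n/2}$.

\begin{step}
  If $\abs{z}\geq R$, then $\abs{k_0(a,b)}\leq e^{-\eps n^{1/5}/8}$.
\end{step}

Fix $a$.
For $z,w\perp a$ with $\abs{z},\abs{w}\leq r/10$, set $X:=(a+z)(a+w)^*$.
The point $X/\tr X$ is within $r/2$ of $A$ and thus lies in $\mathcal U'$.
Therefore, $q_0(X)=e^{nQ(z,w)}$ with
\[
  Q(z,w):=g(X/\tr X)+\log\tr X.
\]
The function $Q$ is holomorphic in $z$ and $\bar w$ and satisfies $Q(w,z)=\overline{Q(z,w)}$.
Its derivatives up to order three are bounded by $CT_0$.
Calabi's diastasis
\[
  D(z):=Q(z,z)-Q(z,0)-Q(0,z)+Q(0,0)
\]
is real, and
\begin{equation}
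  \label{Eq_Diastasis}
  \abs{k_0(a,b)}=e^{-nD(z)/2}\quad\text{and}\quad\abs{D(z)-L(z)}\leq CT_0\abs{z}^3.
\end{equation}
Here $L$ denotes the Levi form of $z\mapsto Q(z,z)$ at $0$.

If $g$ is replaced by $f$, then $Q(z,z)$ turns into
\[
  \Phi\bigl((a+z)(a+z)^*\bigr)=(1-\eps)\Psi\bigl((a+z)(a+z)^*\bigr)+\eps\log(1+\abs{z}^2).
\]
By Proposition~\ref{Prop_Weights}(3), the Levi form of this smooth function at $0$ is at least $\eps\abs{z}^2$.
By Proposition~\ref{Prop_Phase}(2), it differs from $L(z)$ by at most $CT_0r\abs{z}^2$.
The choice of $r$ thus ensures that
\begin{equation}
  \label{Eq_Levi}
  \tfrac12\eps\abs{z}^2\leq L(z)\leq CT_0\abs{z}^2
\end{equation}
and $D(z)\geq\eps\abs{z}^2/4$ for $\abs{z}\leq r/10$.
This proves the claim for $R\leq\abs{z}\leq r/10$.

Since $\Psi$ is a weight,
\[
  \Phi(ab^*)\leq\tfrac12\bigl(f(A)+f(B)\bigr)-\tfrac12\eps\log(1+\abs{z}^2).
\]
Hence, for $\abs{z}\geq r/10$, \eqref{Eq_Main} and Proposition~\ref{Prop_Phase}(2) give
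\[
  \abs{k_0(a,b)}\leq\exp n\bigl(2T_0r^3-\tfrac12\eps\log(1+r^2/100)\bigr)\leq e^{-\eps r^2n/400}.
\]
For $n\geq T$, this is at most $e^{-\eps n^{1/5}/8}$.

\begin{step}
  There is a function $\lambda\geq(Tn)^{-m}$ on $\bS$ such that for every $s\in\mathcal H$
  \[
    \iint_{\abs{z}\leq R}k_0(a,b)s(b)\overline{s(a)}\,\rd b\,\rd a\geq\frac12\int_{\bS}\lambda\abs{s}^2.
  \]
\end{step}

The left-hand side is real, because $k_0(b,a)=\overline{k_0(a,b)}$.
Write $s=pe^{-n\psi/2}$ and fix $a$.
If $b=t(a+z)$ with $t\in\C$ and $\abs{z}\leq R$, then
\[
  q_0(ab^*)=\bar t^{\,n}e^{nQ(0,z)},\quad p(b)=t^np(a+z),\quad\text{and}\quad\psi(b)=Q(z,z)+\log\abs{t}^2.
\]
Therefore,
\[
  k_0(a,b)s(b)=e^{-nD(z)}\tilde s(z)\quad\text{with}\quad\tilde s(z):=p(a+z)e^{n(Q(0,0)/2-Q(z,0))}.
\]
The function $\tilde s$ is holomorphic and $\tilde s(0)=s(a)$.

The map $b\mapsto z$ pushes the measure on $\bS$ forward to the Fubini--Study measure $\nu$ on $a^\perp\cong\C^m$.
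Both $\nu$ and $L$ are invariant under $z\mapsto e^{i\vartheta}z$.
Hence, by the mean value property,
\[
  \int_{\abs{z}\leq R}e^{-nL}\tilde s\,\rd\nu=\lambda(a)s(a)
  \quad\text{with}\quad
  \lambda(a):=\int_{\abs{z}\leq R}e^{-nL}\,\rd\nu.
\]
On the unit ball, $\nu$ is comparable to the Lebesgue measure.
Thus \eqref{Eq_Levi} gives $\lambda\geq(Tn)^{-m}$.

By \eqref{Eq_Diastasis}, for $\abs{z}\leq R$ and $n\geq T$ we have $n\abs{D-L}\leq Tn^{-1/5}\leq1$.
This has two consequences.
First,
\[
  \Bigl|\int_{\abs{z}\leq R}k_0(a,b)s(b)\,\rd b-\lambda(a)s(a)\Bigr|
  \leq Tn^{-1/5}\int_{\abs{z}\leq R}\abs{k_0(a,b)}\abs{s(b)}\,\rd b.
\]
Second, rescaling $z$ by $\sqrt2$,
\[
  \int_{\abs{z}\leq R}\abs{k_0(a,b)}\,\rd b\leq2\int_{\abs{z}\leq R}e^{-nL/2}\,\rd\nu\leq C\lambda(a).
\]
Since $\abs{k_0}$ and $\abs{z}$ are symmetric in $a$ and $b$, and $2\abs{s(a)}\abs{s(b)}\leq\abs{s(a)}^2+\abs{s(b)}^2$, the second estimate implies
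\[
  \iint_{\abs{z}\leq R}\abs{k_0(a,b)}\abs{s(a)}\abs{s(b)}\,\rd b\,\rd a\leq C\int_{\bS}\lambda\abs{s}^2.
\]
Multiply the first estimate by $\abs{s(a)}$ and integrate.
This bounds the left-hand side of the claim from below by $(1-Tn^{-1/5})\int\lambda\abs{s}^2$, which suffices for $n\geq T$.

\medskip
The three steps together show that, on $\mathcal H$,
\[
  \hat k_{\sigma_0}\geq\tfrac12(Tn)^{-m}-e^{-\eps n^{1/5}/8}-e^{-\gamma n/2}.
\]
The right-hand side exceeds $e^{-\eps n}$ as soon as $\eps n^{1/5}$ and $\gamma n$ exceed $C\log(Tn)$.
This is a condition of the form $n\geq T$.
\qed

\appendix

\section{The relative entropy of entanglement}
\label{Sec_Relative}

This appendix applies Proposition~\ref{Prop_Realization} to a second regularized quantity.

\begin{definition}
  The \textbf{PPT relative entropy of entanglement} is
  \[
    E_R(\rho):=\min\{\tr\rho(\log\rho-\log\sigma):\sigma\text{ is a PPT state}\}.
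  \]
  It is subadditive.
  Its \textbf{regularization} is $E_R^\infty(\rho):=\lim_{n\to\infty}\frac1nE_R(\rho^{\otimes n})$.
\end{definition}

\begin{theorem}
  \label{Thm_Relative}
  There is an absolute constant $c>0$ and a constant $C$, which can be computed from $d$, such that for every state $\rho$ on $V$ and every $n\geq1$
  \[
    0\leq\frac1nE_R(\rho^{\otimes n})-E_R^\infty(\rho)\leq Cn^{-c}.
  \]
\end{theorem}

\begin{proof}
  The first inequality is a consequence of subadditivity.
  Let $\sigma_N$ be optimal for $E_R(\rho^{\otimes N})$.
  By convexity, it can be taken to be symmetric.
  Set
  \[
    t_N:=-\frac1N\tr(\rho^{\otimes N}\log\sigma_N)=\frac1NE_R(\rho^{\otimes N})+H\in[0,\log d]
    \quad\text{and}\quad t:=t_N+\eps.
  \]
  Denote by $\Pi$ the spectral projection of $\sigma_N$ for $[e^{-Nt},1]$.
  By Markov's inequality, $\tr(\Pi\rho^{\otimes N})\geq\eps/(\log d+\eps)$.
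  Set
  \[
    \theta:=\frac1N\log\abs{\sigma_N[\,\cdot\,]}\quad\text{and}\quad v(a):=\frac1N\log\abs{\inner{\Pi x^{\otimes N}}{a^{\otimes N}}}.
  \]
  As in the proof of Proposition~\ref{Prop_ProtocolToModel}, these satisfy the hypotheses of Proposition~\ref{Prop_Spectrum} for large $N$.

  Let $n\geq T$ and let $\sigma$ be an $\eps$--realization of the PPT weight $\theta$.
  Then $\sigma':=\frac12(\sigma/\tr\sigma+d^{-n})$ is a PPT state commuting with $\sigma$.
  By Proposition~\ref{Prop_Spectrum} and because $\tr\sigma\leq e^{C\delta n}$,
  \[
    -\tr(\rho^{\otimes n}\log\sigma')\leq\log2+n(t+C\delta)+\eps n\log d.
  \]
  Letting $N\to\infty$ gives $\frac1nE_R(\rho^{\otimes n})\leq E_R^\infty(\rho)+C\delta$.
  Choose $\eps$ as in the proof of Theorem~\ref{Thm_Main}.
\end{proof}

\begin{remark}
  Ao, Philip, and Streltsov \cite{APS} identify $E_R^\infty$ with the regularized relative entropy with respect to the limit of a hierarchy of relaxations.
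  Combined with \cite{FFF,LMR}, this offers another route to the computability of $E_R^\infty$.
  What Theorem~\ref{Thm_Relative} adds is a polynomial rate for the defining sequence itself.
\end{remark}

\end{document}
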